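\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Domain walls trap vortices in a Rabi coupled two-component Bose-Einstein condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complex-valued minimizers of the Rabi coupled Gross-Pitaevskii energy in two dimensions, in the whole segregated range of parameters. Every entire minimizer is a vacuum, a flat domain wall, a vortex in one phase, or a wall carrying a single vortex. The last type always exists, because a vortex has strictly less energy on the wall than in the bulk. One-dimensional symmetry therefore fails already in the plane. We then describe the ground states in a disc with a wall and $d$ vortices, and expand their energy up to $o(1)$. For weak Rabi coupling, all the vortices line up on the wall and form a sheet.
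\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem}
In a two-component condensate, a coherent Rabi drive transfers atoms between two hyperfine states and ties together the phases of their wave functions. With the chemical potential included, the energy of $\Psi=(\psi_1,\psi_2)\in\mathbb{C}^2$ in the unit disc $B$ is
\begin{equation}\label{energy}
E_\ep(\Psi)=\int_B\frac12|\nabla\Psi|^2+\frac{W(\Psi)}{\ep^2},\qquad
W(\Psi)=\frac{(1-|\Psi|^2)^2}{4}+\frac{\Lambda-1}{2}\,|\psi_1\bar\psi_2-c_0|^2 .
\end{equation}
Here $\Lambda$ is the intercomponent coupling, $\omega$ is the Rabi frequency, and $c_0=\omega/(\Lambda-1)$. Throughout the paper we are in the segregated range
\[
\Lambda>1,\qquad 0<c_0<1/2 .
\]
The potential then vanishes on two circles $S^1a_\pm=\{e^{i\theta}a_\pm\}$, where $a_-=(\bar u,\bar v)$, $a_+=(\bar v,\bar u)$, $0<\bar u<\bar v$, $\bar u^2+\bar v^2=1$ and $\bar u\bar v=c_0$. The model thus has two kinds of defects: walls between the two circles, and vortices winding around them. In the simulations of \cite{AM} the two combine into vortex sheets. For the physical picture of a vortex absorbed by a wall, see also \cite{Ni}.

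Aftalion and Sourdis \cite{AS} began the analysis of these simulations with the one-dimensional wall. This is a positive solution $g=(u,v)$ of
\begin{equation}\label{ode}
u''=u^3-u+\Lambda v^2u-\omega v,\qquad v''=v^3-v+\Lambda u^2v-\omega u,\qquad g(\pm\infty)=a_\pm ,
\end{equation}
which they described for $\Lambda$ large and for $\Lambda$ near $1$. Aftalion, Farina and Nguyen \cite{AFN} proved that it is unique up to translation, with $u'>0>v'$. They also proved that positive solutions with uniform limits $a_\pm$ are one-dimensional in every dimension. Wu and Zhang \cite{WZ} obtained this symmetry for monotone solutions in $\R^3$. We normalize $g$ by $u(0)=v(0)$ and write $\sigma=\int_\R|g'|^2$ for its energy.

These results concern positive solutions, which have no vortices. Vortex patterns in segregated condensates were analyzed in \cite{ASa} for $\omega=0$, where the two phases are independent. Interfaces between wells of positive dimension were studied in \cite{LPW}, without vortices. Planar entire minimizers have been classified when the potential vanishes on one circle \cite{Sa1,Sh}, and for a potential with three point wells \cite{Ge}. We are not aware of a result in which a free wall and vortices are treated together. That is the subject of this paper.

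\subsection{Main results}
Write $e(\Psi)=\frac12|\nabla\Psi|^2+W(\Psi)$ and $E(\Psi;D)=\int_De(\Psi)$. An \emph{entire minimizer} is a map $\Psi\in H^1_{loc}(\R^2;\mathbb{C}^2)$ which minimizes $E$ in every disc for its own boundary values. We set
\[
\rho=(\rho_1,\rho_2)=(|\psi_1|,|\psi_2|),\qquad V=\{x:\ \Re(\psi_1\bar\psi_2)\le c_0/2\},
\]
and call $V$ the \emph{vortex set}. On a closed curve avoiding $V$, both components are nonzero and have the same degree. The core energies $\gamma_b$ and $\gamma_w$ of a vortex in the bulk and on the wall are the limits, as $R\to\infty$, of
\begin{align*}
\gamma_b(R)&=\min\{E(\Psi;B_R):\Psi=e^{i\arg x}a_+\text{ on }\partial B_R\}-\pi\log R,\\
\gamma_w(R)&=\min\{E(\Psi;B_R):\Psi=e^{i\arg x}g(x_1)\text{ on }\partial B_R\}-E(g(x_1);B_R)-\pi\log R .
\end{align*}
We shall see that these limits exist and are finite.

\begin{thm}\label{thmA}
Let $\Psi$ be an entire minimizer. Then $V$ is bounded, the degree $k$ of $\Psi$ on large circles is $0$ or $\pm1$, and $\Psi$ is of one of the following types.
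\begin{enumerate}
\item A vacuum: $\Psi=e^{i\theta}a_\pm$ with $\theta$ constant.
\item A flat wall: $\Psi=e^{i\theta}g(n\cdot x+s)$ with $\theta,s$ constant and $|n|=1$.
\item A bulk vortex: $k=\pm1$, $\Psi$ approaches one of the circles $S^1a_\pm$ at infinity, and
\[E(\Psi;B_R)=\pi\log R+\gamma_b+o(1).\]
\item A wall vortex: $k=\pm1$, there is a unit vector $n$ such that $\rho(Rx)\to a_\pm$ in $L^1_{loc}$ on $\{\pm n\cdot x>0\}$ as $R\to\infty$, and
\[E(\Psi;B_R)=2\sigma R+\pi\log R+\gamma_w+o(1).\]
\end{enumerate}
All four types occur, and
\begin{equation}\label{binding}
\gamma_w<\gamma_b .
\end{equation}
\end{thm}

A wall vortex, extended trivially, is a minimizer in every dimension $N\ge2$. So a minimizing interface of \eqref{energy} need not be one-dimensional. In contrast with the layered solutions of \cite{ABG}, the two ends of this wall have the same profile. The obstruction to symmetry is a degree.

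We next turn to the ground states of \eqref{energy}. As in \cite{BBH}, we create vortices through the boundary data. Let $h:\partial B\to S^1$ be smooth, of degree $d\ge1$, and impose
\begin{equation}\label{bc}
\Psi=h(x)\,g(x_1/\ep)\quad\text{on }\partial B .
\end{equation}
For distinct points $b_1,\dots,b_d\in B$, let $\mathcal{W}(b)$ be the renormalized energy of \cite[Chapter I]{BBH}. It is defined by
\begin{equation}\label{ren}
\min\ \frac12\int_{B\setminus\bigcup B_s(b_j)}|\nabla w|^2=\pi d\log\frac1s+\mathcal{W}(b)+o(1)\quad\text{as }s\to0,
\end{equation}
the minimum being taken over $S^1$-valued maps equal to $h$ on $\partial B$ and of degree one around each hole. It is continuous, and tends to $+\infty$ when two points collide or one reaches $\partial B$. Let $I=B\cap\{x_1=0\}$, and put $\gamma(x)=\gamma_w$ on $I$ and $\gamma(x)=\gamma_b$ elsewhere.

\begin{thm}\label{thmB}
Let $\Psi_\ep$ minimize $E_\ep$ under \eqref{bc}. Then, as $\ep\to0$,
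\begin{equation}\label{expansion}
E_\ep(\Psi_\ep)=\frac{2\sigma}{\ep}+\pi d|\log\ep|+\min_b\Big\{\mathcal{W}(b)+\sum_{j=1}^d\gamma(b_j)\Big\}+o(1),
\end{equation}
and $\rho_\ep\to a_\pm$ in $L^1$ on the half discs $\{\pm x_1>0\}$. Along a subsequence of any sequence $\ep\to0$, the vortex set is contained in $d$ discs $B_{L\ep}(b_j^\ep)$ with $L$ fixed, and $(b^\ep_j)$ converges to a minimizer $(b_j)$ in \eqref{expansion}. Moreover, $\Psi_\ep(b_j^\ep+\ep x)$ converges in $C^2_{loc}$ to a wall vortex if $b_j\in I$, and to a bulk vortex otherwise.
\end{thm}

The wall is therefore a trap of depth $\gamma_b-\gamma_w$, which competes with the mutual repulsion of the vortices. Our last result is that the trap prevails when the Rabi coupling is weak.

\begin{thm}\label{thmC}
Fix $\Lambda>1$. For small $\omega$ we have $\gamma_b-\gamma_w\ge\frac{2\pi}{3}|\log\omega|-C(\Lambda)$. Consequently, for every $h$ there is $\omega_0>0$ such that, if $0<\omega<\omega_0$, all $d$ vortices in Theorem \ref{thmB} are wall vortices. Their positions minimize $\mathcal{W}$ among configurations on $I$.
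\end{thm}

\subsection{Method of proof}
The wall costs energy of order $R$, while the position of a vortex is decided at order one. We remove the wall energy with the geodesic distance calibration of \cite{St}, modified so that the remainder detects the vortex set pointwise.

The classification comes from comparing $\Psi$ with explicit fillings of large circles. This follows the scheme of Sandier \cite{Sa1} and Shafrir \cite{Sh}, now with a wall of unknown position. In the disc, we show that the remainder obeys the Ginzburg-Landau lower bound on circles, even on those tangent to the wall. The ball construction of Sandier and Jerrard \cite{Sa2,Je} then applies, and we conclude along the lines of \cite{BBH}.

Inequality \eqref{binding} holds because the total density dips inside the wall. Low density is known to pin vortices \cite{LM}. Here it produces an attraction of order $1/D$ at distance $D$, which dominates all the errors made in placing a wall next to a bulk vortex.

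\subsection{Open questions}
Theorem \ref{thmA} classifies minimizers by type. We do not know whether the two vortex profiles are unique up to symmetries. We also keep $d$ fixed and impose it through the boundary. It remains to treat rotation, with a number of vortices that grows as $\ep\to0$, and to decide when it pays to create a wall in order to host them.

\subsection{Outline of the paper}
Section \ref{sec2} concerns the equilibria and the flat wall. In Section \ref{sec3} we classify entire minimizers. Section \ref{sec4} treats the disc and completes the proofs of Theorems \ref{thmA} and \ref{thmB}. Theorem \ref{thmC} is proved in Section \ref{sec5}. The letters $c,C$ denote positive constants that may depend on $\Lambda$, $\omega$ and $h$.

\section{Equilibria and the flat wall}\label{sec2}
Since $\bar u\ne\bar v$, the map $\Psi\mapsto(|\Psi|^2,\psi_1\bar\psi_2)$ has rank three along $S^1a_\pm$. Hence, on bounded sets, $W$ is comparable to the squared distance to its zero set.

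Critical points of $E$ satisfy $\frac12\Delta|\Psi|^2\ge|\Psi|^4-(1+\omega)|\Psi|^2$. This gives $|\Psi|^2\le1+\omega$, by the Keller-Osserman argument for entire solutions and by the maximum principle for our Dirichlet problems. With elliptic estimates, all the minimizers considered below satisfy
\begin{equation}\label{lip}
|\Psi|+|\nabla\Psi|\le C .
\end{equation}

\subsection{The heteroclinic connection}
The one-dimensional energy has a minimizer among maps into $[0,\infty)^2$ that join $a_-$ to $a_+$. Its energy is the distance between $a_\pm$ for the metric $\sqrt{2W}\,|d\rho|$; see \cite{St}. As $W(\rho)\le W(\Psi)$, any such minimizer solves \eqref{ode}, and it is positive by the maximum principle. By \cite{AFN}, it is a translate of $g$. We have $\frac12|g'|^2=W(g)$, and $g$, $g'$ converge exponentially at $\pm\infty$. We recall the following bounds (compare \cite{AFN}).

\begin{lem}\label{lemg}
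We have $uv\ge c_0$, $|g|\le1$ and $|g|\not\equiv1$.
\end{lem}
\begin{proof}
Let $\alpha=\Lambda-1$, $A=|g|^2-1$ and $H=uv-c_0$, so that $u''=Au+\alpha Hv$ and $v''=Av+\alpha Hu$. Put $A^*=\sup A\ge0$ and $H^*=-\inf H\ge0$. If $H^*>0$, then at a minimum point of $uv$ we have $0\le(\log uv)''\le2A^*-2\alpha H^*$. So $\alpha H^*\le A^*$ in all cases. Next,
\[
\tfrac12A''=|g'|^2+A|g|^2+2\alpha Huv .
\]
If $A^*>0$, at a maximum point of $A$ this gives $0\ge A^*-2\alpha c_0H^*\ge(1-2c_0)A^*$, which is false. Thus $A^*=H^*=0$. The same identity excludes $A\equiv0$.
\end{proof}

Extending a minimizer by its boundary formula, and using $|g|\le1$, we see that $\gamma_b(R)$ and $\gamma_w(R)$ are nonincreasing in $R$.

\subsection{A strict calibration}
No point of the closed set $\{\rho_1\rho_2\le\frac{15}{16}c_0\}$ lies on a shortest path from $a_-$ to $a_+$. The sum of the distances to $a_\pm$ is continuous and proper, so it is at least $\sigma+c$ on this set. Let $\chi(\rho)\in[0,1]$ be continuous, supported in this set, and equal to $1$ where $\rho_1\rho_2\le\frac78c_0$. Put $\widetilde W=(1-\kappa\chi)W$. For small $\kappa>0$, the curve $g$ is still a shortest path for the metric $\sqrt{2\widetilde W}\,|d\rho|$.

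Let $\Phi$ be the distance from $a_-$ in this metric, truncated at $\sigma$. Then
\[
|\nabla\Phi|^2\le2\widetilde W,\qquad \Phi(g)'=|g'|^2,\qquad \Phi\le C|\rho-a_-|^2,\qquad\sigma-\Phi\le C|\rho-a_+|^2 .
\]
Write $\psi_j=\rho_je^{i\theta_j}$ and $f=\Phi(\rho)$. We have $W(\Psi)=\widetilde W(\rho)+P$, where
\[
P=\kappa\chi(\rho)W(\rho)+\omega\big(\rho_1\rho_2-\Re(\psi_1\bar\psi_2)\big)\ge0 .
\]
Hence, for every unit vector $n$, almost everywhere,
\begin{equation}\label{mu}
\mu_n:=e(\Psi)-\partial_nf\ \ge\ \frac12|\partial_{n^\perp}\rho|^2+\frac12\sum_j\rho_j^2|\nabla\theta_j|^2+P .
\end{equation}
For a flat wall with normal $n$ we have $\mu_n=0$, so flat walls are entire minimizers.

By construction $P\ge c$ where $\Re(\psi_1\bar\psi_2)\le\frac34c_0$. In view of \eqref{lip},
\begin{equation}\label{Pbound}
P\ge c\quad\text{within distance $c$ of }V .
\end{equation}
Outside $V$ we have $\rho_j\ge c$. There the relative phase $\varphi=\theta_2-\theta_1$ can be taken in $(-\frac\pi2,\frac\pi2)$, and $P\ge c\varphi^2$. With $t=\rho_2^2/|\rho|^2$ and $J=\nabla\theta_1+t\nabla\varphi$,
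\begin{equation}\label{current}
\sum_j\rho_j^2|\nabla\theta_j|^2=|\rho|^2\big(|J|^2+t(1-t)|\nabla\varphi|^2\big).
\end{equation}

\section{The entire problem}\label{sec3}
\subsection{The phase on a circle}
On a circle $\Gamma$, a prime denotes the derivative in arclength. We set
\[
F(\Gamma)=\int_\Gamma\frac12|\Psi'|^2+W(\Psi),\qquad p(\Gamma)=\int_\Gamma\frac12\sum_j\rho_j^2(\theta_j')^2+P .
\]

\begin{lem}\label{lemphase}
Let $\Gamma$ have radius $r\ge1$ and avoid $V$, and let $k$ be the degree on $\Gamma$. If $p(\Gamma)\le K/r$ and $F(\Gamma)\le K\sqrt r$, then
\[
p(\Gamma)\ge\frac{\pi k^2}{r}+c\int_\Gamma\Big(\theta_1'-\frac kr\Big)^2-C_Kr^{-5/4}.
\]
\end{lem}
\begin{proof}
Here $J=\theta_1'+t\varphi'$, and all norms are in $L^2(\Gamma)$. The hypotheses give
\[
|k|\le C_K,\qquad\|J\|+\|\varphi\|\le C_Kr^{-1/2},\qquad\|t'\|+\||\rho|^2-1\|\le C_Kr^{1/4}.
\]
Therefore
\[
\int_\Gamma|\rho|^2J=2\pi k-\int_\Gamma t'\varphi+\int_\Gamma(|\rho|^2-1)J=2\pi k+O(r^{-1/4}),\qquad\int_\Gamma|\rho|^2=2\pi r+O(r^{3/4}).
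\]
Expanding the square, we obtain
\[
\frac12\int_\Gamma|\rho|^2J^2=\frac12\int_\Gamma|\rho|^2\Big(J-\frac kr\Big)^2+\frac{\pi k^2}r+O(r^{-5/4}).
\]
We conclude by \eqref{current}, since $(\theta_1'-k/r)^2\le2(J-k/r)^2+2(\varphi')^2$.
\end{proof}

\subsection{Filling a disc}
\begin{lem}\label{lemscalar}
Let $r$ be large, and let $w:\partial B_r\to S^1$ have degree $k$, with $|w'|\le C$ and $y:=r\int|w'|^2\le Cr$. Let $G:B_r\to\R^2$ satisfy $|G|\le1$ and $|\nabla G|\le C$. Then $w$ has an extension to $B_r$, constant along rays in $\{r-1<|x|<r\}$, with
\[
E(wG;B_r)\le E(G;B_r)+C(1+\sqrt y)\log r .
\]
If $y\le K$, it has such an extension with $E(wG;B_r)\le E(G;B_r)+\pi|k|\log r+C_K$.
\end{lem}
\begin{proof}
Where $|w|=1$ we have $e(wG)\le e(G)+\frac12|\nabla w|^2$. Where $|w|<1$ we have $e(wG)\le C+|\nabla w|^2$. The outer unit layer adds a bounded amount, so we disregard it.

Let $N$ be the integer part of $10+\sqrt y$, and $\ell=r/N$. Cut the outer annulus of width $\ell$ radially into $N$ equal cells. Put $w=1$ inside the annulus, and interpolate the phase on the radial sides with $|\nabla w|\le C/\ell$. Each cell is uniformly bi-Lipschitz to a disc of radius $\ell$. In that disc, extend $w$ homogeneously of degree zero and multiply by $\min(1,|x|)$. A cell with outer side $S$ costs at most $C(1+\ell\int_S|w'|^2)\log r$. The sum is at most $C(N+y/N)\log r$.

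If $y\le K$, interpolate the phase in $B_r\setminus B_{r/2}$, at cost $C_K$, to that of a product of $|k|$ unit vortices. Place them in $B_{r/4}$ at mutual distances at least $c_Kr$, and cut them off in unit discs. They cost $\pi|k|\log r+C_K$.
\end{proof}

Suppose that $\Psi=w(G+\zeta)$ on $\partial B_r$. To restore this trace, we replace $wG$ by $w(G+\eta\zeta)$ in a unit layer $A$ adjacent to the circle. Here $\zeta$ and $w$ are constant along rays, and $\eta=1-\big||x|-r\big|$. Since $\sqrt W$ is locally Lipschitz,
\begin{equation}\label{layer}
E(w(G+\eta\zeta);A)^{1/2}\le E(wG;A)^{1/2}+C\|\zeta\|_{H^1(\partial B_r)} .
\end{equation}

Fix $\delta_0$ so small that every path between the closed $\delta_0$-balls around $a_-$ and $a_+$ has energy at least $0.9\,\sigma$. A \emph{crossing} of a circle is a minimal arc along which $\rho$ joins these two balls. The number of crossings is even and at most $F/(0.9\,\sigma)$. In each crossing we mark a point where $\rho_1=\rho_2$. The marked points cut the circle into arcs of alternating signs, and
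\begin{equation}\label{arcs}
|\rho-a_\pm|^2\le CW(\rho)\quad\text{on an arc of sign }\pm .
\end{equation}
A circle without crossings satisfies \eqref{arcs} with a single sign.

We call $\partial B_r$ \emph{simple} in two cases:
\begin{itemize}
\item it has no crossing, and we put $\varkappa=0$;
\item it has exactly two marked points, at distance at least $r/2$, and we put $\varkappa=2\sigma$.
\end{itemize}
For a simple circle we write $Y=F(\partial B_r)-\varkappa$.

\begin{lem}\label{lemfill}
Let $\Psi$ minimize $E$ in $B_r$ and satisfy \eqref{lip}, with $F(\partial B_r)\le F_0$ and $r$ large. Constants may depend on $F_0$.

(a) Let $\ell$ be the total length of the chords subtending the arcs of either one of the two signs, with $\ell=0$ if there is no crossing. Then $E(\Psi;B_r)\le\sigma\ell+C\sqrt r\log r$.

(b) If $\partial B_r$ is simple, then $p(\partial B_r)\le Y+Ce^{-cr}$. There is $\delta_1\in(0,\sigma)$ such that, if moreover $Y\le\delta_1$, then $\dist(\partial B_r,V)\ge c$ and
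\begin{equation}\label{fill1}
E(\Psi;B_r)\le\varkappa r+C\big(1+\sqrt{rY_+}\big)\log r .
\end{equation}
If in addition $rY\le K$, and $k$ is the degree on $\partial B_r$, then
\begin{equation}\label{fill2}
E(\Psi;B_r)\le\varkappa r+\pi|k|\log r+C_K .
\end{equation}
\end{lem}
\begin{proof}
(a) By symmetry, consider the arcs of sign $+$. Let $l_j$ be the signed distance to the line through the $j$th chord, positive on the side of its arc. Put $G=g(\max_jl_j)$, or $G=a_\pm$ if there is no crossing. Then $e(G)\le\sum_j|g'(l_j)|^2$. Moving a chord parallel to itself by $s$ changes its length by at most $C\sqrt{r|s|}$. Hence $E(G;B_r)\le\sigma\ell+C\sqrt r$.

By \eqref{Pbound}, the set $V\cap\partial B_r$ is covered by a bounded number of disjoint arcs with lengths between $1$ and $C$. Put $w=e^{i\theta_1}$ outside these arcs, and interpolate inside them, so that $|w'|\le C$ and $\int|w'|^2\le C$. Let $\zeta=\bar w\Psi-G$. By \eqref{arcs} and $\varphi^2\le CP$,
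\begin{equation}\label{mismatch}
\|\zeta\|^2_{H^1}+E(wG;A)\le C+C\sum_j\int_{\partial B_r}e^{-c|l_j|}\le C\sqrt r .
\end{equation}
Lemma \ref{lemscalar} with $y\le Cr$, together with \eqref{layer}, gives the required competitor.

(b) We have $F=p+\int\frac12|\rho'|^2+\widetilde W(\rho)$, so the first claim is clear if $\varkappa=0$. Let $\varkappa=2\sigma$. Parametrize the arc of sign $-$ from its midpoint, and let $m(s)$ be the integral of $\frac12|\rho'|^2+\widetilde W$ over $[-s,s]$. By \eqref{arcs}, $f(s)+f(-s)\le C_1m'(s)$.

If $C_1m'-m\ge\epsilon>0$ on $[0,r/4]$, then $F_0\ge m(r/4)\ge\epsilon(e^{r/4C_1}-1)$. So there is $s$ with
\[f(s)+f(-s)\le m(s)+Ce^{-cr}.\]
We argue likewise with $\sigma-f$ on the other arc. On the two remaining pieces of the circle we use $\frac12|\rho'|^2+\widetilde W\ge|f'|$. Adding up gives $F\ge p+2\sigma-Ce^{-cr}$.

For small $\delta_1$, \eqref{Pbound} now keeps the circle away from $V$. We may take $w=e^{i\theta_1}$, and then $y\le C(1+rY_+)$. The chord, if there is one, meets the circle at an angle bounded below, so the left side of \eqref{mismatch} is bounded. Also $E(G;B_r)\le\varkappa r$. Lemma \ref{lemscalar} and \eqref{layer} give \eqref{fill1} and \eqref{fill2}.
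\end{proof}

\subsection{Gluing with a vanishing error}
For a simple circle, $G$ and $\zeta$ will keep the meaning they have in the last proof. Thus $G$ is a flat wall or a constant, and $\zeta=e^{-i\theta_1}\Psi-G$. The finiteness of $\gamma_b$ and $\gamma_w$ is obtained in \eqref{growth} below, from Lemmas \ref{lemphase} and \ref{lemscalar} alone.

\begin{lem}\label{lemglue}
Let $\Psi$ be an entire minimizer. Consider a sequence of simple circles with $r\to\infty$, with the same $\varkappa$ and the same degree $k\in\{0,\pm1\}$, such that $rY\to\pi k^2$. If $\varkappa=2\sigma$, assume that the chord has length $2r-o(r)$. Then $\|\zeta\|_{H^1}\to0$, and
\begin{align*}
E(\Psi;B_r)&\le E(G;B_r)+o(1)&&\text{if }k=0,\\
E(\Psi;B_r)&=E(G;B_r)+\pi\log r+\gamma+o(1)&&\text{if }k=\pm1,
\end{align*}
where $\gamma=\gamma_b$ if $\varkappa=0$ and $\gamma=\gamma_w$ if $\varkappa=2\sigma$.
\end{lem}
\begin{proof}
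Since $p\to0$, we have $\|\varphi\|_{H^1}\to0$. So the first claim reduces to $\|\rho-G\|_{H^1}\to0$. For $\varkappa=0$ this follows from \eqref{arcs}.

For $\varkappa=2\sigma$, parametrize the circle from a marked point. Along a subsequence $\rho$ converges locally, weakly in $H^1$, to a map joining the two wells, by \eqref{arcs}. Each of the two limits has energy at least $\sigma$, while $F\to2\sigma$. So both are $g$, up to orientation, and the convergence is strong. The energy outside large fixed neighborhoods of the marked points is then small, and it controls $\rho-a_\pm$ in $H^1$ there. The trace of $G$ has the same limits and uniformly small tails, because the chord becomes orthogonal to the circle. This proves the first claim.

Lemma \ref{lemphase} gives $r\int(\theta_1'-k/r)^2\to0$. If $k=0$, the phase extends to $B_r$ with energy $o(1)$, and \eqref{layer} concludes.

Let $k=\pm1$, and let $q=o(r)$ be the midpoint of the chord, with $q=0$ if $\varkappa=0$. We interpolate $\theta_1$ to $k\arg(x-q)$ plus a constant, either in $B_r\setminus B_{r/2}(q)$ or in $B_{2r}(q)\setminus B_r$. In both cases the phase has energy $\pi\log2+o(1)$, and the correction \eqref{layer} costs $o(1)$. We complete the first map with the minimizer defining $\gamma(r/2)$, and the second with $\Psi$. By the symmetries of $E$, this gives
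\[
\gamma(2r)-o(1)\le E(\Psi;B_r)-E(G;B_r)-\pi\log r\le\gamma(r/2)+o(1).\qedhere
\]
\end{proof}

\subsection{The classification}
\begin{thm}\label{thmclass}
Every entire minimizer has a bounded vortex set and is of one of the four types of Theorem \ref{thmA}.
\end{thm}
\begin{proof}
Write $E(r)=E(\Psi;B_r)$ and $F(r)=F(\partial B_r)$.

\emph{Step 1: there is at most one wall.} Interpolation to $a_+$ in a unit layer gives $E(r)\le Cr$. So for fixed $\epsilon>0$, each interval $[r,(1+\epsilon)r]$ contains a radius where $F\le C/\epsilon$. On that circle, the arcs of one of the signs make up at most half of the length. Lemma \ref{lemfill}(a) yields $\limsup E(r)/r\le\pi\sigma$. Hence there are arbitrarily large radii with $F\le3.5\,\sigma$. These circles have at most two crossings, so $\liminf E(r)/r\le2\sigma$.

If $\liminf E(r)/r<\sigma$, there are arbitrarily large radii with $F<\sigma$. They have no crossing, so $\liminf E(r)/r=0$. In this case we put $\varkappa=0$.

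Otherwise we put $\varkappa=2\sigma$. Then Lemma \ref{lemfill}(a) shows that every large circle with $F\le3.5\,\sigma$ has exactly two marked points, at distance at least $r/2$.

In both cases let $X(r)=E(r)-\varkappa r$ and $Y(r)=F(r)-\varkappa$. We have
\[
\liminf_{r\to\infty}\frac{X(r)}r\le0,\qquad X'=Y+\frac12\int_{\partial B_r}|\partial_r\Psi|^2,
\]
and every large circle with $Y\le\delta_1$ is simple, with this value of $\varkappa$.

\emph{Step 2: a logarithmic bound.} Let $\beta$ be an increasing $C^1$ function. Suppose that $X>\beta$ at some large radius and $X<\beta$ at a larger one. At an intermediate radius we then have $X=\beta$ and $Y\le\beta'$. If $\beta'\le\delta_1$ there, \eqref{fill1} gives
\begin{equation}\label{touch}
\beta\le C\big(1+\sqrt{r\beta'}\big)\log r .
\end{equation}

First take $\beta=A\log^2r+\epsilon r$ with $0<\epsilon\le\delta_1/2$. If $A$ is large, then $\beta'\le\delta_1$ and \eqref{touch} fails, beyond a radius independent of $\epsilon$. Letting $\epsilon\to0$, we get $X\le A\log^2r$ for large $r$.

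Next take $\beta=A_1\log r/(1-\epsilon\log r)$, which blows up at a finite radius and satisfies $r\beta'=\beta^2/(A_1\log^2r)$. At a large radius where $X=\beta$, the first bound gives $\beta'\le\delta_1$. Then \eqref{touch} reads $\beta\le C\log r+C\beta/\sqrt{A_1}$, which fails for large $A_1$. Letting $\epsilon\to0$, we get $X\le A_1\log r$ for large $r$.

\emph{Step 3: the degree.} Put $K=A_1+1$. There are arbitrarily large radii with $rY\le K$. Let $k_*$ be the lower limit of the absolute value of the degree along all such radii. Lemmas \ref{lemphase} and \ref{lemfill}(b) give $\pi k_*^2\le K$ and
\[
Y(r)\ge\frac{\pi k_*^2}r-Cr^{-5/4}\quad\text{for all large }r .
\]
Hence $X\ge\pi k_*^2\log r-C$. On the other hand, \eqref{fill2} gives $X\le\pi k_*\log r+C$ along a sequence. Therefore $k_*\in\{0,1\}$, the difference $X-\pi k_*^2\log r$ has a finite limit, and
\begin{equation}\label{finite}
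\int_1^\infty\Big|Y-\frac{\pi k_*^2}{r}\Big|\,dr+\int_{\R^2}|\partial_r\Psi|^2<\infty .
\end{equation}
A distant point of $V$ forces $Y>\delta_1$ on an interval of radii of fixed length. So $V$ is bounded, and the degree on large circles is a constant $k=\pm k_*$.

By \eqref{finite}, $rY\to\pi k^2$ along a sequence of radii. If $\varkappa=2\sigma$, the chords have length $2r-o(r)$, by Lemma \ref{lemfill}(a) and $X\ge-C$. Thus Lemma \ref{lemglue} applies. When $\varkappa=2\sigma$, it also gives
\begin{equation}\label{ftrace}
\int_{\partial B_r}|f-\Phi(G)|\le C\int_{\partial B_r}\big(\sqrt{W(G)}+|\zeta|\big)|\zeta|\to0 .
\end{equation}

\emph{Step 4: the case $k=0$.} If $\varkappa=0$, then $E(r)\to0$ along the sequence, and $\Psi$ is a vacuum. If $\varkappa=2\sigma$, let $n_r$ be the normal of the flat wall $G$. Since $e(G)=\partial_{n_r}\Phi(G)$, the divergence theorem and \eqref{ftrace} give
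\[
\int_{B_r}\mu_{n_r}=E(\Psi;B_r)-E(G;B_r)+o(1)\le o(1).
\]
Hence $\mu_n\equiv0$ for a limit $n$ of the $n_r$. By \eqref{mu}, $V$ is empty, the two phases are equal constants, and $\rho$ depends only on $n\cdot x$. The energy of this profile is the total increase of $f$, so it is at most $\sigma$. It is positive because $E(r)\sim2\sigma r$. The profile therefore joins $a_-$ to $a_+$ with energy $\sigma$, and is a translate of $g$.

\emph{Step 5: the case $k=\pm1$.} If $\varkappa=0$, then \eqref{finite} and \eqref{lip} imply that $W(\Psi)\to0$ at infinity. So $\Psi$ approaches one of the two circles, and Lemma \ref{lemglue} identifies the limit of $X-\pi\log r$ as $\gamma_b$.

Let $\varkappa=2\sigma$. Using $|\partial_rf|\le\sqrt{2W}\,|\partial_r\Psi|$, $E(r)\le Cr$ and \eqref{finite}, we find
\[
\int_r^\infty\!\!\int_{S^1}|\partial_rf(s\xi)|\,d\xi\,ds\le\Big(\int_{|x|>r}\frac{2W}{|x|^2}\Big)^{1/2}\Big(\int_{|x|>r}|\partial_r\Psi|^2\Big)^{1/2}=o(r^{-1/2}).
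\]
Thus $f(r\,\cdot)$ converges in $L^1(S^1)$ at the rate $o(r^{-1/2})$. By \eqref{ftrace}, the limit is $\sigma$ times the indicator of a half circle $\{n\cdot\xi>0\}$. Together with $\int_{B_r}W\le Cr$, this gives the convergence of $\rho(Rx)$.

The rate shows that the marked points of our sequence lie within $o(\sqrt r)$ of the line $\{n\cdot x=0\}$. Hence $E(G;B_r)=2\sigma r+o(1)$, and Lemma \ref{lemglue} identifies the limit of $X-\pi\log r$ as $\gamma_w$.
\end{proof}

\section{The limit $\ep\to0$}\label{sec4}
We rescale to $B_R$ with $R=1/\ep$. Let $\Psi$ minimize $E$ in $B_R$ with boundary values $h(x/|x|)G$, and extend it outside $B_R$ by this formula. The main case is $G=g(x_1)$, but in the next two subsections we also allow $G\equiv a_+$. Put $\mu=e(\Psi)-\partial_1f$. Then $V\subset B_R$ and, by Lemma \ref{lemscalar},
\begin{equation}\label{upper}
\int_{B_R}\mu=E(\Psi;B_R)-E(G;B_R)\le\pi d\log R+C,\qquad\int_{B_{3R}\setminus B_R}\mu\le C .
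\end{equation}

\subsection{The energy on a circle}
The following estimate holds wherever the circle lies with respect to the wall.

\begin{lem}\label{lemcircle}
For almost every circle $\Gamma$ of a concentric family, of radius $r\ge1$ and avoiding $V$, with degree $k$,
\[
\int_\Gamma\mu\ge\min\Big\{\frac{\pi(d+1)^2}r,\ \frac{\pi k^2}r+c\int_\Gamma\Big(\theta_1'-\frac kr\Big)^2\Big\}-Cr^{-5/4}.
\]
\end{lem}
\begin{proof}
We may assume that $\int_\Gamma\mu\le\pi(d+1)^2/r$. Since $p(\Gamma)\le\int_\Gamma\mu$, Lemma \ref{lemphase} applies once we know that $\int_\Gamma e\le C\sqrt r$.

Let $\tau$ be the unit tangent. The part of $\Gamma$ where $|\tau_1|<r^{-1/2}$ has length at most $C\sqrt r$, and $e\le C$. The rest consists of two arcs $S$, on each of which $\tau_1$ has a sign. There we use
\[
e=\mu+\partial_1f,\qquad\tau_1\partial_1f=f'-\tau_2\partial_2f,\qquad|\partial_2f|\le2\sqrt{e\mu},
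\]
the last bound coming from \eqref{mu}. Since $|\int_Sf'|\le\sigma$, we get
\[
r^{-1/2}\int_Se\le\int_S|\tau_1|e\le\sigma+\int_S\mu+2\Big(\int_Se\int_S\mu\Big)^{1/2}.
\]
This gives $\int_Se\le C\sqrt r$.
\end{proof}

\subsection{The location of the vortices}
\begin{pro}\label{procomp}
Along a subsequence of any sequence $R\to\infty$, there are a fixed $L$ and points $z_1,\dots,z_m\in V$, with mutual distances tending to infinity, such that:
\begin{enumerate}
\item $V\subset\bigcup B_L(z_j)$, and the degree on $\partial B_L(z_j)$ is $1$ for $j\le d$ and $0$ for $j>d$;
\item for $j\le d$, the points $z_j/R$ converge to distinct points $b_j$ of the open disc $B$;
\item for $j\le d$, $\Psi(z_j+\cdot)$ converges in $C^2_{loc}$ to a bulk vortex or a wall vortex $\Psi_j$. It is a bulk vortex if $b_j\notin I$ or if $G\equiv a_+$.
\end{enumerate}
\end{pro}
\begin{proof}
We use the ball growth of \cite{Sa2,Je}, in the form of \cite[Theorem 4.2]{SS}. Starting from finitely many disjoint closed discs, each disc is dilated about its center by the factor $e^\tau$ in time $\tau$. Discs that touch are merged into a disc that contains them and whose radius is the sum of their radii. The total radius grows like $e^\tau$. At time $\tau$, the $e^\tau$-dilate of each initial disc is contained in one of the current discs.

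Take a maximal $1$-separated subset of $V$, with $N$ points. By \eqref{Pbound}, the unit discs around them carry $\mu$-mass at least $cN$. In particular $N\le C\log R$. Merge these discs, and let them grow until the time $T=\log(R/N)$. They stay in $B_{3R}$.

At time $\tau>0$ all radii $r_i$ are at least $e^\tau$, and the degrees $k_i$ add up to $d$. Hence $\sum\min\{k_i^2,(d+1)^2\}\ge d$, with equality only if every $k_i$ is $0$ or $1$. Applying Lemma \ref{lemcircle} to at most $d+1$ of the circles $\Gamma_i$, we get
\begin{equation}\label{rate}
\sum_ir_i\int_{\Gamma_i}\mu\ge\pi d-Ce^{-\tau/4}.
\end{equation}
The right side improves by $\pi$ if some $k_i\notin\{0,1\}$. Integration in time gives
\begin{equation}\label{growth}
\int_{B_{3R}}\mu\ge cN+\pi d\log(R/N)-C .
\end{equation}
For $h=x/|x|$ this shows that $\gamma_b$ and $\gamma_w$ are finite. In general, comparison with \eqref{upper} gives $N\le C$.

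Along a subsequence we can thus cover $V$ by discs $B_L(z_j)$ with diverging mutual distances. We restart the growth from these discs, up to the time $T=\log R-O(1)$ when the total radius is $R$. By \eqref{upper}, the estimate \eqref{rate} can be improved by a fixed positive amount only during a set of times of bounded measure. We use this three times.

First, no merging occurs for a time tending to infinity. So all initial degrees are $0$ or $1$, which proves (1).

Second, if $|z_i-z_j|=o(R)$ for distinct $i,j\le d$, these points lie in a disc of degree at least $2$ for an unbounded time. This is impossible.

Third, suppose that $\dist(z_j,\partial B_R)=o(R)$ for some $j\le d$. The disc containing $z_j$ has radius $r\le Ce^\tau$ and contains $B_{e^\tau}(z_j)$. During an unbounded time, $r=o(R)$ and a fixed fraction of its boundary lies outside $B_R$, where $|\theta_1'|\le C/R$. Then $\int(\theta_1'-1/r)^2\ge c/r$, and Lemma \ref{lemcircle} improves \eqref{rate}. This is again impossible, and (2) follows.

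By elliptic estimates, a subsequence of $\Psi(z_j+\cdot)$ converges to an entire minimizer of degree one. By Theorem \ref{thmclass} it is a bulk vortex or a wall vortex.

It remains to prove the last assertion. The function $f-\Phi(G)$ vanishes outside $B_R$, and its $x_2$-derivative is $\partial_2f$. Since $E(\Psi;B_R)\le CR$,
\begin{equation}\label{poincare}
\int|f-\Phi(G)|\le2R\int_{B_R}|\partial_2f|\le4R\int_{B_R}\sqrt{e\mu}\le CR^{3/2}\sqrt{\log R}.
\end{equation}
Let $b_j\notin I$ or $G\equiv a_+$. Integrating $e=\mu+\partial_1f$ against a cutoff at scale $R$, we get $E(\Psi;B_{sR}(z_j))=o(R)$ for a small fixed $s$.

We claim that $E(\Psi;B_r(z_j))\le\sigma r$ for $r_1\le r\le sR$, with $r_1$ fixed. If not, there is a radius $r\ge r_1$ where equality holds and $F\le\sigma$. This circle has no crossing, so Lemma \ref{lemfill}(a) gives $\sigma r\le C\sqrt r\log r$. That is false if $r_1$ is large. The claim passes to the limit $\Psi_j$, which is therefore not a wall vortex.
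\end{proof}

Taking $G\equiv a_+$ and $h=x/|x|$, we see that bulk vortices exist.

\subsection{The binding inequality}
\begin{pro}\label{probind}
We have $\gamma_w<\gamma_b$.
\end{pro}
\begin{proof}
Let $U$ be a bulk vortex of degree one. Exchanging the components if necessary, we may assume that it approaches $S^1a_+$.

\emph{Step 1: the far field of $U$.} Put $\delta=\dist(U,S^1a_+)$. For large $|x|$ we have $D^2W(U)\ge-C\delta$ and $|DW(U)|\ge c\delta$. As in \cite{CS},
\[
\Delta e=|D^2U|^2+2D^2W(U)[\nabla U,\nabla U]+|DW(U)|^2\ge-Ce^2 .
\]
For functions $e\ge0$ satisfying this inequality in a planar disc $B_r(x)$, the small energy estimate \cite{Sc} gives $e(x)\le Cr^{-2}\int_{B_r(x)}e$ once the integral is below a fixed threshold. The energy of $U$ in $B_{s|x|}(x)$ is at most $\pi\log\frac{1+s}{1-s}+o(1)$. Choosing $s$ small, we obtain $e(U)\le C|x|^{-2}$.

For large $|x|$, let $\vartheta$ be the phase of $a_+\cdot U$, and write $U=e^{i\vartheta}(a_++\xi)$. Then $a_+\cdot\Im\xi=0$, so $W(U)$ is comparable to $|\xi|^2$. Also $|\nabla\vartheta|\le C/|x|$. We have
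\[
e(U)=\tfrac12|a_++\xi|^2|\nabla\vartheta|^2+\tfrac12|\nabla\xi|^2+\nabla\vartheta\cdot\Im(\bar\xi\cdot\nabla\xi)+W(a_++\xi).
\]
With $M=|\xi|^2+|\nabla\xi|^2$, it follows that
\begin{equation}\label{far}
cM-C|x|^{-4}\le e(U)-\tfrac12|\nabla\vartheta|^2\le CM+C|x|^{-4}.
\end{equation}
The upper bound persists when $\xi$ is multiplied by a cutoff with bounded gradient.

The function $\vartheta-\arg x$ is single valued, so its gradient is orthogonal to $\nabla\arg x$ in $L^2$ of every centered annulus. Since $E(U;B_R)-\pi\log R$ is bounded, \eqref{far} shows that $M$ and $|\nabla(\vartheta-\arg x)|^2$ are integrable at infinity.

\emph{Step 2: truncation.} For large $D$, choose $s\in(D/4,D/2)$ with $\int_{s<|x|<s+1}M=o(1/D)$, and cut off $\xi$ in this annulus. We obtain a map $U_D$ equal to $e^{i\vartheta}a_+$ outside $B_{s+1}$. By \eqref{far}, its energy exceeds that of $U$ by at most $o(1/D)$ on every disc containing $B_{s+1}$.

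\emph{Step 3: insertion of a wall.} In the box $\{-\frac53D<x_1<-\frac43D,\ |x_2|<D\}$ we have $\int|\nabla\vartheta|^2\ge c$. By Lemma \ref{lemg}, $1-|g|^2$ is nonnegative and has positive integral. Averaging over $D'\in(D,2D)$, we find $D'$ such that the flat wall $G=g(x_1+D')$ satisfies
\[
\frac12\int_{|x|>s+2}(1-|G|^2)|\nabla\vartheta|^2\ge\frac cD .
\]
Define $\Psi=U_D$ in $B_{s+1}$ and $\Psi=e^{i\vartheta}G$ outside $B_{s+2}$, with linear interpolation between $a_+$ and $G$ in the remaining annulus. The interpolation costs $O(e^{-cD})$. Outside $B_{s+2}$,
\[
e(\Psi)=e(G)+e(U_D)-\tfrac12(1-|G|^2)|\nabla\vartheta|^2 .
\]
Let $q=(-D',0)$, and fix $D$ large. For some $c_1>0$ and all large $R$,
\[
E(\Psi;B_R(q))\le E(G;B_R(q))+\pi\log R+\gamma_b-\frac{c_1}D .
\]
Along a sequence of radii, $R\int_{\partial B_R(q)}|\nabla(\vartheta-\arg(x-q))|^2\to0$. We can then interpolate the phase in $B_{2R}(q)\setminus B_R(q)$ to $\arg(x-q)$ plus a constant, with energy $\pi\log2+o(1)$. Hence $\gamma_w\le\gamma_b-c_1/D$.
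\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
From now on $G=g(x_1)$, so that $E(G;B_R)=2\sigma R+o(1)$. By \eqref{binding}, the function $\gamma$ is lower semicontinuous, and the minimum in \eqref{expansion} is attained.

\emph{Upper bound.} Fix distinct points $b_j$ and a small $s$. By \cite[Chapter I]{BBH}, the expansion \eqref{ren} is realized by maps $w$ equal to a constant multiple of $e^{i\arg(x-b_j)}$ on each $\partial B_s(b_j)$. Use $w(x/R)G$ outside the discs $B_{sR}(Rb_j)$. Inside them, use the minimizers defining $\gamma_w(sR)$ or $\gamma_b(sR)$. Near a disc with $b_j\notin I$, we first replace $G$ by $a_\pm$, at an exponentially small cost. Using $|G|\le1$, and letting $R\to\infty$ and then $s\to0$, we get
\begin{equation}\label{limsup}
\limsup_{R\to\infty}\Big(\int_{B_R}\mu-\pi d\log R\Big)\le\mathcal{W}(b)+\sum_j\gamma(b_j).
\end{equation}

\emph{Lower bound.} Take the subsequence of Proposition \ref{procomp}. Let $\gamma_j$ be $\gamma_b$ or $\gamma_w$, according to the type of $\Psi_j$. By Propositions \ref{procomp} and \ref{probind}, $\gamma_j\ge\gamma(b_j)$. Fix $r$ large and $s$ small. We consider three regions.

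In the \emph{core} $B_r(z_j)$, $j\le d$, the integral of $\mu$ converges to $E(\Psi_j;B_r)-\int_{\partial B_r}f\nu_1$. Here $\nu$ is the outer normal and $f$ is computed for $\Psi_j$. The last integral is at most $2\sigma r$, since $0\le f\le\sigma$. For a bulk vortex it is at most $CF(\partial B_r)$, which tends to zero as $r\to\infty$, by the bound $e\le C|x|^{-2}$. By Theorem \ref{thmclass}, the core contributes at least $\pi\log r+\gamma_j-o_r(1)$.

In the \emph{neck} $\{r<|x-z_j|<sR\}$, we discard the circles that meet some $B_{L+1}(z_i)$ with $i>d$. Their radii tend to infinity and form a set of bounded measure. The other circles have degree one. By Lemma \ref{lemcircle}, the neck contributes at least $\pi\log(sR/r)-Cr^{-1/4}-o(1)$.

In the \emph{outer region}, the integral of $\mu$ is now bounded, by \eqref{upper}. We return to the unit disc. Away from the finitely many limits of $z_i/R$ with $i>d$, the maps $e^{i\theta_1}$ are bounded in $H^1$. They converge weakly, along a subsequence, to a map $w=e^{i\theta}$. This map has finite energy and points are removable for $H^1$, so it is admissible in \eqref{ren}.

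In these variables and on these sets, $\|\varphi\|_{L^2}\le C\ep$ and $\|\nabla t\|_{L^2}\le C\ep^{-1/2}$. Hence
\[t\nabla\varphi=\nabla(t\varphi)-\varphi\nabla t\to0\]
in distributions. Also $|\rho|\to1$ in $L^2$, so $|\rho|J\rightharpoonup\nabla\theta$ weakly in $L^2$. By \eqref{mu}, \eqref{current} and \eqref{ren}, the outer region contributes at least $\pi d\log(1/s)+\mathcal{W}(b)-o_s(1)$.

None of these estimates uses the discs $B_{L+1}(z_i)$ with $i>d$. Each of them carries mass at least $c$, by \eqref{Pbound}. Letting $R\to\infty$, then $r\to\infty$ and $s\to0$, we obtain
\[
\liminf_{R\to\infty}\Big(\int_{B_R}\mu-\pi d\log R\Big)\ge\mathcal{W}(b)+\sum_j\gamma_j+c\,(m-d).
\]

\emph{Conclusion.} Comparison with \eqref{limsup} proves \eqref{expansion}. It also shows that $m=d$, that $b$ is a minimizer, and that $\gamma_j=\gamma(b_j)$. Since $\gamma_w<\gamma_b$, the limit $\Psi_j$ is a wall vortex exactly when $b_j\in I$. The convergence of $\rho_\ep$ follows from \eqref{poincare} and $\int_{B_R}W\le CR$. This proves Theorem \ref{thmB}.

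For $h=x/|x|$ we have $\mathcal{W}(b)=-\pi\log(1-|b|^2)$. The minimum in \eqref{expansion} is then attained only at $0\in I$, so wall vortices exist. With Theorem \ref{thmclass} and Propositions \ref{procomp} and \ref{probind}, this proves Theorem \ref{thmA}. \qed

\section{The weak coupling limit}\label{sec5}
We fix $\Lambda$ and assume that $c_0\le1/8$. In this section constants do not depend on $\omega$. Indeed, the rank condition of Section \ref{sec2} still holds for $c_0=0$. So \eqref{lip}, the bound $\sigma\le C$, and the comparison of $W$ with the squared distance to its zero set are all uniform.

\subsection{The vortex on the wall}
\begin{pro}\label{prow}
We have $\gamma_w\le-\frac{2\pi}3|\log\omega|+C$ for small $\omega$.
\end{pro}
\begin{proof}
Put $\ell=\omega^{-2/3}$. On $(-\infty,0)$ we have $u\le v$, so $(u-\bar u)^2\le CW(g)$. Since $u$ is increasing and $\int W(g)\le C$, we get $u^2\le C/\ell$ on $(-\infty,-\ell/2)$. Likewise $v^2\le C/\ell$ on $(\ell/2,\infty)$. Moreover $\int(uv-c_0)^2\le C$, so $\int_{-3\ell}^{3\ell}uv\le C\sqrt\ell$.

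We place the vortex of each component on the side where that component is scarce. Fix maps $\hat w_1,\hat w_2:\bar B_3\to S^1$ equal to $x/|x|$ on $\partial B_3$. We take them smooth except at $y_1=(-1,0)$ and $y_2=(1,0)$ respectively, with $\hat w_j=e^{i\arg(x-y_j)}$ near $y_j$. In $B_{3\ell}$, put
\[
w_j(x)=\min(1,|x-\ell y_j|)\,\hat w_j(x/\ell),\qquad\Psi=\big(u(x_1)w_1,\,v(x_1)w_2\big).
\]
The two unit discs where $|w_j|<1$ cost at most $C$. Elsewhere $W(\Psi)\le W(g)+2\omega uv$. Therefore
\begin{align*}
E(\Psi;B_{3\ell})-E(g;B_{3\ell})&\le C+\int_{B_{3\ell}}\tfrac12u^2|\nabla w_1|^2+\tfrac12v^2|\nabla w_2|^2+2\omega uv\\
&\le C+C\frac{\log\ell}\ell+C\omega\ell^{3/2}\le C .
\end{align*}
Hence $\gamma_w\le\gamma_w(3\ell)\le C-\pi\log\ell$.
\end{proof}

\subsection{The vortex in the bulk}
\begin{pro}\label{prob}
We have $\gamma_b\ge-C$.
\end{pro}
\begin{proof}
Let $\Psi$ be the minimizer defining $\gamma_b(R)$. Put $\psi=a_+\cdot\Psi$ and $Q=\int_{B_R}W(\Psi)$. Then $\psi=e^{i\arg x}$ on $\partial B_R$, and $|\nabla\psi|\le|\nabla\Psi|\le C$.

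We have $|\psi|=1$ on $S^1a_+$ and $|\psi|=2c_0\le\frac14$ on $S^1a_-$. Hence $W(\Psi)\ge c(1-|\psi|^2)^2$ wherever $|\psi|\ge\frac12$. By the coarea formula, some level set of $|\psi|$ between $\frac12$ and $\frac34$ has length at most $CQ$. By the isoperimetric inequality, $\{|\psi|<\frac12\}$ has area at most $CQ^2$. It follows that
\[\int_{B_R}(1-|\psi|^2)^2\le C(1+Q)^2.\]

The Ginzburg-Landau lower bound of \cite{BBH} states that, for these boundary values and every $\lambda>0$,
\[
\int_{B_R}\frac12|\nabla\psi|^2+\frac{(1-|\psi|^2)^2}{4\lambda^2}\ge\pi\log\frac R\lambda-C .
\]
Taking $\lambda=1+Q$, we obtain
\[
E(\Psi;B_R)\ge\pi\log R+Q-\pi\log(1+Q)-C\ge\pi\log R-C .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
The lower bound on $\gamma_b-\gamma_w$ follows from Propositions \ref{prow} and \ref{prob}. The function $\mathcal{W}$ does not depend on $\omega$. So, for small $\omega$,
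\[
\gamma_b-\gamma_w>\min_{I^d}\mathcal{W}-\min_{B^d}\mathcal{W}.
\]
A configuration with a point outside $I$ then cannot be a minimizer in \eqref{expansion}, and Theorem \ref{thmB} concludes the proof. \qed

\end{document}
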